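\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\SCont}{\operatorname{SCont}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Strict contactomorphisms and exotic smooth structures]{Strict contactomorphisms, symplectic homeomorphisms and exotic smooth structures}
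\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed symplectic manifolds which are symplectically homeomorphic but not diffeomorphic, and closed contact manifolds with the same property for strict contact homeomorphisms. Both come from a symplectomorphism which is a uniform limit of Hamiltonian diffeomorphisms and yet is not smoothly isotopic to the identity. Its lift to a prequantization space shows that the identity component of the group of strict contactomorphisms need not be $C^0$--closed in that group. The invariant involved is a $7$--torsion characteristic class coming from smoothing theory.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

One of the founding results of symplectic topology is the theorem of Y.\,Eliashberg and M.\,Gromov that a diffeomorphism which is a uniform limit of symplectomorphisms is symplectic \cite{El,Gr}. It gives a meaning to symplectic homeomorphisms, and these have since become a subject of their own \cite{BHS,BO,HLS,OM}, with a counterpart in contact topology \cite{MS}.\\

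R.\,Casals and O.\,Sp\'a\v{c}il \cite{CS} studied the topology of the group $\SCont(Y,\alpha)$ of strict contactomorphisms, and of the Hamiltonian group below it, by means of Chern--Weil theory. Their characteristic classes are built from integrals of products of Hamiltonians, which are continuous for the uniform norm. Is all of the topology of these groups equally insensitive to derivatives? Two basic questions make this precise.
\begin{itemize}
\item[1.] Are the identity components of $\Symp(M,\omega)$ and $\SCont(Y,\alpha)$ closed in these groups for the $C^0$--topology?
\item[2.] Are symplectically homeomorphic manifolds symplectomorphic, or at least diffeomorphic? Does the same hold for contact manifolds?
\end{itemize}

The results known to us on the first question are on the side of rigidity. A.\,Jannaud \cite{Ja} proved that certain Dehn twists are not uniform limits of symplectomorphisms isotopic to the identity, and M.\,Atallah, C.\,Y.\,Mak and W.\,Wu \cite{AMW} gave a positive answer for a class of rational surfaces. For diffeomorphism groups the corresponding questions have negative answers, because an exotic diffeomorphism of a disc can be shrunk to a point. The exotic symplectomorphisms of R.\,Casals, A.\,Keating and I.\,Smith \cite{CKS} live on discs with a non-standard symplectic form, where this shrinking is not available.\\

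In this article we answer both questions in the negative. The definitions are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:closed}
In every even dimension at least $32$ there exist a closed symplectic manifold $(M,\omega)$ and a symplectomorphism $\Phi$ of $M$ such that $\Phi$ is a uniform limit of Hamiltonian diffeomorphisms, but $\Phi$ is not isotopic to the identity in $\Diff(M)$.
\end{theorem}

\begin{theorem}\label{thm:haupt}
In every even dimension at least $34$ there exist closed symplectic manifolds $N$ and $N'$ which are symplectically homeomorphic but not diffeomorphic.
\end{theorem}

Thus a $C^0$--symplectic manifold may have several smoothings, and the symplectic analogue of the Hauptvermutung is false. The manifolds $M$ and $N$ are explicit: each is the product of a torus and a Kodaira--Thurston manifold. Passing to prequantization spaces we obtain the contact versions.

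\begin{theorem}\label{thm:contact}
\begin{itemize}
\item[1.] In every odd dimension at least $33$ there exist a closed manifold $Y$ with a contact form $\alpha$ and an element of $\SCont(Y,\alpha)$ which is a uniform limit of elements of the identity component $\SCont_0(Y,\alpha)$, but is not isotopic to the identity in $\Diff(Y)$.
\item[2.] In every odd dimension at least $35$ there exist closed manifolds with contact forms which are related by a strict contact homeomorphism conjugating their Reeb flows, but are not diffeomorphic.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:groups}
The groups $\Ham(M,\omega)$ and $\Symp_0(M,\omega)$ need not be $C^0$--closed in $\Symp(M,\omega)$. The groups $\SCont_0(Y,\alpha)$ and $\Cont_0(Y,\xi)$ need not be $C^0$--closed in $\SCont(Y,\alpha)$ and $\Cont(Y,\xi)$ respectively.
\end{corollary}

We do not know of an exotic symplectomorphism of the standard ball. The point of the proof is that one is not needed. It is enough to have a \emph{family} of symplectomorphisms of the ball which is exotic as a whole, and the parameter space may have torsion in its homology. Such a family can be shrunk fibrewise, and its parameters can be made part of the symplectic manifold. Smoothing theory assigns a class $\vartheta$ to any family of compactly supported diffeomorphisms of Euclidean space, and our main construction reads as follows.

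\begin{proposition}\label{prop:family}
In every even dimension at least $8$ there exist a symplectic nilmanifold $B$ and a smooth family $\gamma=(\gamma_b)_{b\in B}$ of compactly supported symplectomorphisms of the standard $\R^{24}$ with $\vartheta(\gamma)\neq0$.
\end{proposition}

The class $\vartheta(\gamma)$ has order $7$, so it is not seen by Chern--Weil theory. It originates in the $7$--torsion of the group of Milnor's exotic $7$--spheres.\\

Several ingredients are borrowed. The use of periodic homotopy classes to produce families of diffeomorphisms of a fixed disc follows D.\,Crowley, T.\,Schick and W.\,Steimle \cite{CSS}. The reparametrized Dehn twists are those of G.\,Dimitroglou Rizell and J.\,D.\,Evans \cite{DE}. Trading parameters for symplectic dimensions is Thurston's coupling construction \cite{Th}, and it appears as a symplectic Gromoll map in \cite{CKS}. Changing the framing of the support is a symplectic form of the classical Milnor--Munkres--Novikov pairing. Finally, we tell smoothings of an aspherical manifold apart as F.\,T.\,Farrell and L.\,E.\,Jones do in \cite{FJ}.\\

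The method has clear limits. It needs torsion, so it says nothing on the two questions for spheres, projective spaces or tori, and it does not decide whether $\Symp_c(\R^{2n})$ or $\Cont(\S^{2n+1},\xi_{\mathrm{st}})$ is connected. The $C^0$--flux conjecture \cite{LMP,Bu} concerns the closure of $\Ham$ inside $\Symp_0$ and is not affected. We have not tried to minimize the dimensions.\\

The article is organized as follows. Section \ref{sec:prelim} collects the definitions and the facts we need from smoothing theory. In Section \ref{sec:disc} we construct a family of diffeomorphisms of $\R^{11}$, and in Section \ref{sec:ball} we turn it into the family of Proposition \ref{prop:family}. Section \ref{sec:symp} contains the proofs of Theorems \ref{thm:closed} and \ref{thm:haupt}, and Section \ref{sec:cont} that of Theorem \ref{thm:contact}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}
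We write $I=(0,1)$ and $\S^1=\R/\Z$. The Hamiltonian $H$ of a vector field $X$ satisfies $i_X\omega=dH$. A map between manifolds with contact forms is a \emph{strict contact} map if it pulls back one form to the other.

\begin{definition}
A homeomorphism $h$ between symplectic manifolds is a \emph{symplectic homeomorphism} if $h$ and $h^{-1}$ are, near every point, uniform limits of smooth symplectic embeddings. A \emph{strict contact homeomorphism} is defined in the same way using strict contact embeddings.
\end{definition}

This local definition is the one which underlies the notion of a $C^0$--symplectic manifold, see \cite{BO,HLS}. A global approximation would of course force the two manifolds to be diffeomorphic.\\

{\bf Prequantization spaces}. Let $(M,\omega)$ have an integral symplectic class and let $m\geq1$. There is a principal $\S^1$--bundle $\pi\colon Y\longrightarrow M$ with a connection form $\alpha$ such that $d\alpha=m\pi^*\omega$. Then $\alpha$ is a contact form, and its Reeb flow $R_t$ is the circle action. A vector field $X$ with Hamiltonian $H$ has a unique lift $\widetilde X$ with $\alpha(\widetilde X)=-mH$, and this lift preserves $\alpha$.\\

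{\bf Nilmanifolds}. A nilmanifold is the quotient of a simply connected nilpotent Lie group by a lattice. Products of nilmanifolds and principal circle bundles over nilmanifolds are again nilmanifolds \cite{PS}.

\subsection{Smoothing theory}\label{ssec:smoothing}
Our reference is \cite[Essays IV and V]{KS}. The Whitney sum makes $\Top/\Or\longrightarrow B\Or\longrightarrow B\Top$ a fibration of infinite loop spaces \cite{BV}. The homotopy groups of $\Top/\Or$ are finite, and $\pi_7(\Top/\Or)=\Z/28$. For a manifold $V$ with one-point compactification $V^+$ we put
$$E(V)=[V^+,\Top/\Or].$$
This is the degree zero part of a cohomology theory with compact supports, so stable maps between compactifications act on it. Proper maps induce pullbacks. An open embedding $e$ induces an extension map $e_!$, which is the pullback by the collapse map.\\

Two smooth structures on $V$ which agree outside a compact set give two vector bundle structures on the stable tangent microbundle, and their difference lies in $E(V)$. Let $h\colon V\longrightarrow V'$ be a homeomorphism of smooth manifolds which is a diffeomorphism outside a compact set. We denote by $[h]\in E(V)$ the class of the smooth structure pulled back from $V'$. It has the following properties.
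\begin{itemize}
\item[(S1)] $[h'\circ h]=[h]+h^*[h']$, and $[h]=0$ if $h$ is a diffeomorphism.
\item[(S2)] The class commutes with extension along open embeddings. It commutes with pullback when $h$ is multiplied by the identity of a closed manifold, or lifted to an equivariant homeomorphism of smooth principal circle bundles.
\item[(S3)] The two ends of a homeomorphism $V\times[0,1]\longrightarrow V'\times[0,1]$ which is a diffeomorphism outside a compact set have the same class.
\end{itemize}

By a \emph{topological isotopy} of $V$ we mean a path $(g_s)$ of homeomorphisms, supported in a fixed compact set, from the identity to a diffeomorphism. We reparametrize it to be constant near its ends. Its track $(x,s)\longmapsto(g_s(x),s)$ then has a class
$$\vartheta(g_s)\in E(V\times I).$$
This class is unchanged by a homotopy of the path during which the endpoint moves by a smooth isotopy. In particular we may append a smooth isotopy to the path. Tracks are properly homotopic to the identity, so (S1) and (S2) give
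\begin{equation}\label{eq:add}
\vartheta(g_s\circ g'_s)=\vartheta(g_s)+\vartheta(g'_s),\qquad \vartheta(e\circ g_s\circ e^{-1})=e_!\,\vartheta(g_s)
\end{equation}
for an open embedding $e$. If $V$ is closed, then using the track as a chart on $V\times I$ defines a new smooth structure on $V\times\S^1$. It is diffeomorphic to the mapping torus of $g_1$, and its class is the extension of $\vartheta(g_s)$.\\

Let now $f=(f_z)_{z\in Z}$ be a smooth family of diffeomorphisms of $\R^k$, compactly supported in $Z\times\R^k$. The Alexander isotopy $f_z^s(x)=sf_z(x/s)$ is a topological isotopy of $Z\times\R^k$, and we denote its class by
$$\vartheta(f)\in E(Z\times\R^k\times I)=[Z^+\wedge\S^{k+1},\Top/\Or].$$
The group of homeomorphisms supported in a ball is contractible. Hence any other topological isotopy to $f$ which preserves the projection to $Z$ has the same class.

\begin{theorem}[Morlet; see {\cite{BL} and \cite[Essay V]{KS}}]\label{thm:morlet}
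For $k\geq5$ there is a weak equivalence $\Diff_c(\R^k)\simeq\Omega^{k+1}(\Top(k)/\Or(k))$. Under it $\vartheta(f)$ is, up to sign, the composite
$$Z^+\wedge\S^{k+1}\longrightarrow\Top(k)/\Or(k)\longrightarrow\Top/\Or.$$
The second map is $(k+1)$--connected.
\end{theorem}

The next lemma converts a non-zero class into a statement about diffeomorphism types.

\begin{lemma}\label{lem:nil}
Let $N$ be a nilmanifold of dimension at least $5$, and let $N'$ be a smooth structure on $N$ whose class in $E(N)$ is non-zero. Then $N'$ is not diffeomorphic to $N$.
\end{lemma}
\begin{proof}
Suppose it is. Composing the identity map $N\longrightarrow N'$ with a diffeomorphism $N'\longrightarrow N$ we get a homeomorphism $h$ of $N$ with $[h]\neq0$. By Malcev's theorem \cite{Ma} every homotopy equivalence of $N$ is homotopic to a diffeomorphism, so by (S1) we may assume that $h$ is homotopic to the identity. The homotopy gives a homotopy equivalence of $N\times[0,1]$ which is a homeomorphism on the boundary. The group $\pi_1(N)$ is poly--$\Z$, so this map is homotopic to a homeomorphism relative to the boundary \cite[\S15B]{Wa}, \cite{FH}. Now (S3) gives $[h]=0$, a contradiction.
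\end{proof}

\section{A family of diffeomorphisms of $\R^{11}$}\label{sec:disc}

Let $P^k=\S^{k-1}\cup_7e^k$ be the mod $7$ Moore space. Fix a generator $\beta$ of $\pi_{11}(\mathrm{U}(12))\cong\Z$, and let $\zeta\in\pi_{11}^s\cong\Z/504$ be the image under the $J$--homomorphism of its realification. Realification is an isomorphism away from $2$ in this degree and $J$ is onto. Hence the order of $\zeta$ is divisible by $7$, and the denominator of its complex $e$--invariant is divisible by $7$ exactly once \cite{Ad}.

\begin{proposition}\label{prop:kappa}
There is a map $\kappa\colon P^{20}\longrightarrow\Top/\Or$ which lifts to $\Top(11)/\Or(11)$ and such that the product $\zeta\cdot\kappa\in[P^{31},\Top/\Or]$ is non-zero.
\end{proposition}

\subsection{Topologically trivial vector bundles}
For an oriented real vector bundle $\eta$ over a finite complex $X$ put
$$\Lambda(\eta)=2^{-\operatorname{rk}\eta}\sum_i\Lambda^i(\eta\otimes\C)\in 1+\widetilde K(X)[\tfrac12].$$
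This is a stable class. If $\pm x_j$ are the Chern roots of $\eta\otimes\C$, then $\ch\Lambda(\eta)=\prod\cosh^2(x_j/2)$. We write $\psi^k$ for the Adams operations.

\begin{lemma}\label{lem:sullivan}
If $\eta$ is stably trivial as a topological bundle, then $(\psi^2\Lambda(\eta))^2=\psi^4\Lambda(\eta)$.
\end{lemma}
\begin{proof}
An oriented topological bundle of rank $4l$ has a natural Thom class $\Delta$ in $KO[\frac12]$--theory, compatible with stabilization. Its Pontryagin character is $L^{-1}$ times the cohomological Thom class, where $L$ is the Hirzebruch class. This is Sullivan's orientation \cite{Su}, \cite[Chapter 5]{MM}. Complexify it and define $\theta\in1+\widetilde K(X)[\frac12]$ by $\psi^2\Delta=2^{2l}\theta\Delta$. Then $\theta$ is a stable characteristic class of topological bundles, equal to $1$ on trivial ones. For a vector bundle we have $L=\prod x_j/\tanh x_j$, and so
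$$\ch\theta=\prod\frac{\tanh 2x_j}{2\tanh x_j}=\prod\frac{\cosh^2x_j}{\cosh 2x_j}.$$
Thus $\theta^2\cdot\psi^4\Lambda$ and $(\psi^2\Lambda)^2$ have the same Chern character. The $K[\frac12]$--theory of an oriented Grassmannian is torsion-free, so these two classes agree for the universal bundles, and hence for all vector bundles.
\end{proof}

{\bf Proof of Proposition \ref{prop:kappa}:} Choose $\kappa_0\colon P^8\longrightarrow\Top/\Or$ extending an element of order $7$ of $\pi_7(\Top/\Or)$. We claim that its image in $[P^8,B\Or]$ is non-zero. Let $\mathrm G$ be the monoid of stable self-equivalences of spheres. We have $\pi_8(\mathrm G/\Top)=\Z$, $\pi_9(\mathrm G/\Top)=0$, $\pi_7(\mathrm G)=\Z/240$ and $\pi_8(\mathrm G)=(\Z/2)^2$. It follows that $\pi_7(\Top)$ has no $7$--torsion and that $\pi_8(\Top)$ is a finite $2$--group. Hence $[P^8,\Top]=0$, which proves the claim.\\

By \cite{CN} there is a map $A\colon P^{20}\longrightarrow P^8$ inducing an isomorphism in $K$--theory. Put $\kappa=\kappa_0\circ A$. The map $\kappa_0$ lifts to $\Top(11)/\Or(11)$ by Theorem \ref{thm:morlet}, and therefore so does $\kappa$. The vector bundle on $P^{20}$ defined by $\kappa$ has non-zero complexification in $\widetilde K(P^{20})=\Z/7$.\\

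Represent $\zeta$ by a suspension $\S^{29}\longrightarrow\S^{18}$ with mapping cone $C$, and put $X=P^2\wedge C$. Suppose that $\zeta\cdot\kappa=0$. Then $\kappa$ extends over $X$, and the extension defines a stable vector bundle $\eta$ on $X$ which is topologically trivial. Write $\Lambda(\eta)=1+r$. Products vanish in $\widetilde K(X)$ because $X$ is a suspension, so Lemma \ref{lem:sullivan} reads
\begin{equation}\label{eq:r}
\psi^2(\psi^2r-2r)=0.
\end{equation}

The pinch map $P^2\longrightarrow\S^2$ identifies $\widetilde K(X)$ with $\widetilde K(\S^2\wedge C)/7$. This has a basis $x,y$, where $x$ restricts to a generator on $P^{20}$ and $y$ restricts to zero. If $e$ is the $e$--invariant of $\zeta$, then
$$\psi^2x=2^{10}x+2^{10}(2^6-1)e\cdot y,\qquad\psi^2y=2^{16}y.$$
Now $2^{10}\equiv2^{16}\equiv2\pmod 7$, and $2^6-1=63$ is divisible by $7$ exactly once. Hence $\psi^2$ is a non-trivial Jordan block with eigenvalue $2$. By \eqref{eq:r} the class $r$ is a multiple of $y$, so it vanishes on $P^{20}$.\\

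On the other hand $\eta|_{P^{20}}$ is pulled back from $\S^{20}$, since $\pi_{19}(B\Or)=0$. Expanding $\log\cosh^2(x/2)$ shows that on $\S^{20}$ the class $\Lambda-1$ is the reduced complexification multiplied by $(2^{10}-1)B_{10}/10=31/4$, where $B_{10}=5/66$ is the Bernoulli number. This factor is a unit modulo $7$. Hence $r$ does not vanish on $P^{20}$, a contradiction.\qed

\subsection{The parameter space}\label{ssec:B}
Let $H$ be the circle bundle over $\T^2$ with Euler number $7$, so that $H_1(H;\Z)=\Z^2\oplus\Z/7$. The Kodaira--Thurston manifold $H\times\S^1$ is symplectic \cite{Th}. For $j\geq0$ we put
$$B=H\times\T^{5+2j}$$
and fix a symplectic form $\sigma$ on $B$ with integral class.\\

The $6$--skeleton of $H\wedge\S^4$ is a wedge of spheres and Moore spaces, one of which is $P^6$. The retraction onto $P^6$ extends over the $7$--cells because $\pi_6(P^6)=0$. Let $u$ be the composite
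$$u\colon B\longrightarrow H\times\T^4\longrightarrow H\wedge\S^4\longrightarrow P^6.$$
Each of the three maps has a stable right inverse, so $u^*$ is injective in every cohomology theory.

\begin{corollary}\label{cor:f}
There is a smooth compactly supported family $f=(f_z)$ of diffeomorphisms of $\R^{11}$, parametrized by $Z=B\times\R^2$, such that $\zeta\cdot\vartheta(f)\in[B^+\wedge\S^{25},\Top/\Or]$ has order $7$.
\end{corollary}
\begin{proof}
We have $P^{20}=P^6\wedge\S^2\wedge\S^{12}$. By Theorem \ref{thm:morlet} a lift of $\kappa$ gives a based map $P^6\wedge\S^2\longrightarrow\Diff_c(\R^{11})$. Pull it back by $u$ and approximate it by a smooth family. Then $\zeta\cdot\vartheta(f)=\pm u^*(\zeta\cdot\kappa)$. This is non-zero by Proposition \ref{prop:kappa}, and the group $[P^{31},\Top/\Or]$ is annihilated by $7$.
\end{proof}

\section{A family of symplectomorphisms of the ball}\label{sec:ball}

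This section is devoted to the proof of Proposition \ref{prop:family}. The cotangent lift of $f$ is symplectic, but its support is not compact. A commutator with a Dehn twist makes the support compact in $T^*\S^{11}$. We then use the factor $\R^2$ of $Z$ to make the zero section subcritical, and embed it in $\R^{24}$ with two different framings.

\subsection{Coupling}
Let $(V,d\lambda)$ be either $\R^{2d}$ or $T^*\S^d$, with $d\geq2$. Let $D\subset V$ be a closed round ball or a closed disc bundle respectively.

\begin{lemma}\label{lem:coupling}
Let $(W,\sigma)$ be a symplectic manifold and $W_0\subset W$ a compact set. Let $g(w,x)=(w,g_w(x))$ be a diffeomorphism of $W\times V$, supported in $W_0\times D$, such that every $g_w$ is symplectic. Then there exist $\varepsilon_0>0$ and diffeomorphisms $\chi_{\varepsilon,v}$ of $W\times V$, supported in $W_0\times D$ and smooth in $(\varepsilon,v)\in[0,\varepsilon_0]\times[0,1]$, such that
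\begin{itemize}
\item[1.] $\chi_{\varepsilon,v}=\id$ if $\varepsilon=0$ or $v=0$, and
\item[2.] $g\circ\chi_{\varepsilon,1}$ preserves $\varepsilon^{-1}\sigma+d\lambda$ for $\varepsilon>0$.
\end{itemize}
The same holds with an additional parameter in a closed manifold.
\end{lemma}
\begin{proof}
Since $H^1(V;\R)=0$ and $V\setminus D$ is connected, $g_w^*\lambda-\lambda=dS_w$ for a unique function $S_w$ vanishing outside $D$. The $1$--form $a=g^*\lambda-\lambda-dS$ on $W\times V$ is supported in $W_0\times D$ and vanishes on $TV$. Consider the closed forms
$$\Omega_v=\varepsilon^{-1}\sigma+d\lambda+v\,da,\qquad\text{so that}\quad\Omega_1=g^*\Omega_0.$$
They restrict to $d\lambda$ on $TV$. Identify the $\Omega_v$--orthogonal complement of $TV$ with $TW$ by projection. This complement does not depend on $\varepsilon$, and on it $\Omega_v$ equals $\varepsilon^{-1}\sigma$ plus a form independent of $\varepsilon$. Hence $\Omega_v$ is symplectic for small $\varepsilon$. The solution of $i_X\Omega_v=-a$ lies in this complement, because $a$ vanishes on $TV$. It is therefore $\varepsilon$ times a vector field which is smooth up to $\varepsilon=0$. Let $\chi_{\varepsilon,v}$ be the flow of $X$ in the variable $v$. Moser's argument gives $\chi_{\varepsilon,1}^*\Omega_1=\Omega_0$. No choices were made, so parameters can be added.
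\end{proof}

\subsection{Reparametrized Dehn twists}
Let $n=11$ and let $f$ be the family of Corollary \ref{cor:f}. We extend each $f_z$ by the identity to $\S^n$ and denote its cotangent lift by $f_z^\sharp$. Let $\tau$ be a Dehn twist of $T^*\S^n$ supported in a thin disc bundle $D_\delta$, see \cite{Se}. The commutators
$$c_z=f_z^\sharp\circ\tau\circ(f_z^\sharp)^{-1}\circ\tau^{-1}$$
form a family of symplectomorphisms which is compactly supported in $Z\times T^*\S^n$.

\begin{lemma}\label{lem:twist}
If $\delta$ is small, there is a topological isotopy from the identity to $c$ which preserves the projection to $Z$, and whose class restricts to $\pm2\vartheta(f)$ on $Z\times T^*_y\S^n\times I$ for any $y\in\S^n$.
\end{lemma}
\begin{proof}
Identify $T^*\S^n$ with $T\S^n$ by the round metric. Identify $T\S^n$ with the complement $U$ of the antidiagonal in $\S^n\times\S^n$, compatibly with the first projection and by the exponential map near the zero section. Near the diagonal $f_z\times f_z$ covers $f_z$, preserves the zero section and has fibre derivative $df_z$. Rescaling the fibres deforms it to the bundle map $df_z$. The path $A(A^TA)^{-v}$, $0\leq v\leq1$, then deforms $A=df_z$ to its inverse transpose, which is $f_z^\sharp$. For small $\delta$ this is a homotopy through embeddings of $D_\delta$ in $U$, and it is constant wherever $f_z=\id$. Conjugating $\tau$ by these embeddings we get a smooth isotopy, compactly supported in $Z\times U$, between $c$ and the value at $s=1$ of
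$$c^s_z=(f^s_z\times f^s_z)\circ\tau\circ(f^s_z\times f^s_z)^{-1}\circ\tau^{-1}.$$
Here $f^s_z$ is the Alexander isotopy. By uniform continuity $c^s$ is compactly supported in $Z\times U$ if $\delta$ is small. Thus $(c^s)$ followed by the smooth isotopy is a topological isotopy to $c$, with class $\vartheta(c^s)$.\\

The sphere $\{y\}\times\S^n$ meets $U$ in the fibre $T_y^*\S^n$, and extension from $Z\times\R^n\times I$ to $Z\times\S^n\times I$ is injective. We may therefore compute on $Z\times\S^n\times\S^n\times I$ and restrict to this sphere. Let $F$ be the track of $f^s\times f^s$. It is the composite of the tracks of $f^s\times\id$ and $\id\times f^s$, which are properly homotopic to the identity. By (S1) and (S2),
$$[F]=\mathrm{pr}_1^*\vartheta(f)+\mathrm{pr}_2^*\vartheta(f),\qquad\vartheta(c^s)=[F\tau F^{-1}\tau^{-1}]=[F]-(\tau^{-1})^*[F].$$
The class $[F]$ restricts to $\vartheta(f)$ on $\{y\}\times\S^n$. By the Picard--Lefschetz formula, $\tau^{-1}$ adds $\epsilon$ times the diagonal to the homology class of this sphere, where $\epsilon=\pm1$. The two projections of the image sphere then have degrees $\epsilon$ and $1+\epsilon$. So $(\tau^{-1})^*[F]$ restricts to $(1+2\epsilon)\vartheta(f)$, and the difference is $-2\epsilon\,\vartheta(f)$.
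\end{proof}

\subsection{Two embeddings}
Let $Q=\R^2\times T^*\S^{11}$ with its standard symplectic form. The zero section $\S^{11}\subset Q$ is isotropic and subcritical. For small $\rho$ let $Q_\rho\subset Q$ be the product of the open disc and the open disc bundle of radius $\rho$. The bundle $Q_\rho\longrightarrow\S^{11}$ is trivial, with fibre $\R^{13}$. Let $\iota\colon\S^{13}\longrightarrow Q_\rho^+$ be the inclusion of a compactified fibre.

\begin{lemma}\label{lem:emb}
For small $\rho$ there are symplectic embeddings $e_0,e_1\colon Q_\rho\longrightarrow\R^{24}$ whose collapse maps $\S^{24}\longrightarrow Q_\rho^+$ differ stably by $\pm\iota\circ\zeta$.
\end{lemma}
\begin{proof}
The bundle $TQ|_{\S^{11}}=\C\oplus(T\S^{11}\otimes\C)$ has a unitary trivialization $t_0$. Put $t_1=\beta\cdot t_0$. Each $t_i$ restricts to an isotropic monomorphism $T\S^{11}\longrightarrow\C^{12}$. As a monomorphism this is homotopic to the differential of an embedding, because the Stiefel manifold of $11$--frames in $\R^{24}$ is $12$--connected. By the $h$--principle for subcritical isotropic embeddings \cite{Gr}, \cite[\S12.4]{EM}, it is then homotopic through isotropic monomorphisms to the differential of an isotropic embedding. Extend this homotopy to $t_i$. The isotropic neighbourhood theorem gives a symplectic embedding $e_i$ whose differential along $\S^{11}$ is homotopic to $t_i$.\\

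The Pontryagin--Thom construction identifies the stable homotopy group $\pi_{24}^s(Q_\rho^+)$ with the framed bordism group $\Omega^{\mathrm{fr}}_{11}(\S^{11})=\pi_{11}^s\oplus\Z$. The first summand is the image of $\iota_*$ and the second records the degree. The collapse map of $e_i$ corresponds to the identity map of $\S^{11}$ with the stable framing given by $t_i$. The two degrees agree, and the two framings differ by the realification of $\beta$. So the difference is $(\pm\zeta,0)$.
\end{proof}

{\bf Proof of Proposition \ref{prop:family}:} Apply Lemma \ref{lem:coupling} to $c$, with $W=\R^2$, $V=T^*\S^{11}$ and the additional parameter $b\in B$. Fix a small $\varepsilon>0$. The rescaling
$$(w,q,p)\longmapsto(\varepsilon^{-1/2}r\,w,\,q,\,r^2p)$$
pulls back the standard form of $Q$ to a constant multiple of the form in that lemma. It is isotopic to the identity, and for small $r$ it sends any given compact set into $Q_\rho$. Conjugating by it, we obtain a family $(\widehat c_b)_{b\in B}$ of compactly supported symplectomorphisms of $Q_\rho$. By Lemma \ref{lem:twist} it comes with a topological isotopy preserving the projection to $B$, whose class $\mu\in E(B\times Q_\rho\times I)$ satisfies $\iota^*\mu=\pm2\vartheta(f)$.\\

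Define the compactly supported symplectomorphisms
$$\gamma_b=(e_1\circ\widehat c_b\circ e_1^{-1})\circ(e_0\circ\widehat c_b\circ e_0^{-1})^{-1}$$
of $\R^{24}$. The same formula gives a topological isotopy to $\gamma$ which preserves the projection to $B$, so it computes $\vartheta(\gamma)$. By \eqref{eq:add} and Lemma \ref{lem:emb},
$$\vartheta(\gamma)=e_{1!}\mu-e_{0!}\mu=\pm\zeta\cdot\iota^*\mu=\pm2\,\zeta\cdot\vartheta(f).$$
By Corollary \ref{cor:f} this class has order $7$.\qed

\section{Symplectic homeomorphisms}\label{sec:symp}

\subsection{The Alexander trick in families}
Let $\omega_0$ be the standard form on $\R^{24}$ and on $\T^{24}=\R^{24}/\Z^{24}$. We put
$$(M,\omega)=(B\times\T^{24},\sigma+\omega_0).$$
This is a nilmanifold of dimension $32+2j$ with an integral symplectic class. Let $D_t\subset\R^{24}$ be the closed ball of radius $t$, which we regard as a subset of $\T^{24}$ when $t<\frac12$.

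\begin{proposition}\label{prop:path}
There exist $0<t_0<\frac12$, a constant $K$ and a continuous path $(\Phi^t)_{t\in[0,t_0]}$ of symplectomorphisms of $M$ for the $C^0$--topology, with $\Phi^0=\id$, such that
\begin{itemize}
\item[1.] $\Phi^t$ is supported in $B\times D_t$,
\item[2.] for $t>0$ the path is smooth and is generated by Hamiltonians $H_t$ supported in $B\times D_t$, with $|dH_t|\leq K$ and $|H_t|\leq Kt$, and
\item[3.] the class $\vartheta(\Phi^t)$ has non-zero extension in $E(M\times\S^1)$.
\end{itemize}
\end{proposition}
\begin{proof}
After a rescaling, the family $\gamma$ of Proposition \ref{prop:family} is supported in $B\times D_1$. Apply Lemma \ref{lem:coupling} to it with $W=B$, and put $\Gamma_\varepsilon=\gamma\circ\chi_{\varepsilon,1}$. The map $\delta_t(b,x)=(b,tx)$ satisfies $\delta_t^*(\sigma+\omega_0)=t^2(t^{-2}\sigma+\omega_0)$. Hence
$$\Phi^t=\delta_t\circ\Gamma_{t^2}\circ\delta_t^{-1}$$
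is symplectic for small $t>0$. It is supported in $B\times D_t$ and we extend it to $M$ by the identity. It moves the coordinate in $B$ by $O(t^2)$ and the other coordinate by at most $2t$, so it tends uniformly to the identity as $t\to0$.\\

Let $\mathcal E$ be the Euler vector field of $\R^{24}$ and let $\Gamma'_\varepsilon$ be the velocity field of the path $\varepsilon\longmapsto\Gamma_\varepsilon$. The velocity field of $\Phi^t$ is
$$X_t=(\delta_t)_*\Bigl(t^{-1}\bigl(\mathcal E-(\Gamma_{t^2})_*\mathcal E\bigr)+2t\,\Gamma'_{t^2}\Bigr).$$
The field $\mathcal E-(\Gamma_{t^2})_*\mathcal E$ is bounded. Its component along $B$ is $O(t^2)$, because $\Gamma_0=\gamma$ preserves the projection to $B$. Since $\delta_t$ multiplies the component along $\R^{24}$ by $t$, the field $X_t$ is bounded uniformly in $t$. We have $H^1_c(B\times\R^{24};\R)=0$, so $X_t$ has a Hamiltonian $H_t$ supported in $B\times D_t$. Its differential is uniformly bounded, and integrating radially gives $|H_t|\leq Kt$.\\

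Finally, the paths $t\longmapsto\delta_t\circ\gamma\circ\chi_{t^2,v}\circ\delta_t^{-1}$ tend to the identity as $t\to0$, uniformly in $v\in[0,1]$. They form a homotopy from $(\Phi^t)$ to the Alexander isotopy of a rescaling of $\gamma$. So $\vartheta(\Phi^t)$ is the extension of $\vartheta(\gamma)$. The extension map
$$E(B\times\R^{24}\times I)\longrightarrow E(B\times\T^{24}\times\S^1)$$
is injective, since the collapse $\T^{25}\longrightarrow\S^{25}$ has a stable right inverse.
\end{proof}

We put $H_0=0$, so that $H_t$ is continuous on $[0,t_0]\times M$.\\

{\bf Proof of Theorem \ref{thm:closed}:} Let $\Phi=\Phi^{t_0}$. For $t>0$ the map $\Phi\circ(\Phi^t)^{-1}$ is a Hamiltonian diffeomorphism, and it converges uniformly to $\Phi$ as $t\to0$. The mapping torus of $\Phi$ is a smooth structure on the nilmanifold $M\times\S^1$ with non-zero class. By Lemma \ref{lem:nil} it is not diffeomorphic to $M\times\S^1$. Hence $\Phi$ is not smoothly isotopic to the identity.\qed

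\begin{remark}
The Hamiltonians converge as well. So $\Phi$ is a Hamiltonian homeomorphism in the sense of Y.-G.\,Oh and S.\,M\"uller \cite{OM} which is smooth and symplectic, but is not a Hamiltonian diffeomorphism.
\end{remark}

\subsection{Two smoothings}\label{ssec:two}
Let $N=M\times\T^2$, with coordinates $(s,\theta)$ on $\T^2$ and the symplectic form $\omega+ds\wedge d\theta$. Consider the open subset $N_0=M\times I\times\S^1$. For a smooth function $t\colon[0,1]\longrightarrow[0,t_0]$ we define a homeomorphism of $N_0$ by
\begin{equation}\label{eq:h}
h(x,s,\theta)=\bigl(\Phi^{t(s)}(x),\,s,\,\theta-a(x,s)\bigr),\qquad a(x,s)=t'(s)\,H_{t(s)}\bigl(\Phi^{t(s)}(x)\bigr).
\end{equation}
Where $t(s)>0$ it is smooth. There the first component pulls back $\omega$ to $\omega+ds\wedge da$, and the other two pull back $ds\wedge d\theta$ to $ds\wedge d\theta-ds\wedge da$. So $h$ is symplectic on this region.\\

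{\bf Proof of Theorem \ref{thm:haupt}:} Choose $t(s)$ equal to $0$ for $s\leq\frac13$ and to $t_0$ for $s\geq\frac23$. Then $h$ is the identity for $s\leq\frac13$ and equals $\Phi\times\id$ for $s\geq\frac23$. Define $N'$ to be the topological space $N$ with the following atlas. On $N_0$ we pull back the smooth symplectic structure by $h$, and on the complement of $M\times[\frac13,\frac23]\times\S^1$ we keep the original one. The transition maps are smooth symplectomorphisms, so $N'$ is a closed symplectic manifold.\\

Replace $t$ in \eqref{eq:h} by the positive function $\varepsilon+(1-\varepsilon/t_0)t$. This gives smooth symplectomorphisms $h_\varepsilon$ of $N_0$. The maps $\Phi^t$, their inverses and the functions $H_t$ are continuous up to $t=0$. Hence $h_\varepsilon\to h$ and $h_\varepsilon^{-1}\to h^{-1}$ uniformly as $\varepsilon\to0$. So the identity map $N\longrightarrow N'$ is a symplectic homeomorphism.\\

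The class of $N'$ is the extension of $[h]$. The function $a$ vanishes for $s\notin[\frac13,\frac23]$, and scaling it to zero is an isotopy from $h$ to the track of $(\Phi^t)$ times $\id_{\S^1}$. By (S2) and (S3) the class of $N'$ is the pullback of the class in Proposition \ref{prop:path} under the projection $N\longrightarrow M\times\S^1$. This projection has a section, so the pullback is non-zero. By Lemma \ref{lem:nil} the manifolds $N$ and $N'$ are not diffeomorphic.\qed

\section{Strict contactomorphisms}\label{sec:cont}

We now lift the previous section to prequantization spaces. A class in $E(M)$ may vanish on a circle bundle over $M$. The following lemma shows that this is avoided by rescaling the symplectic form.

\begin{lemma}\label{lem:div}
Let $L$ be a complex line bundle over a closed manifold $X$. There is an integer $m_0\geq1$ such that for every multiple $m$ of $m_0$ the circle bundle $Y\longrightarrow X$ of $L^{m}$ induces an injection $E(X)\longrightarrow E(Y)$.
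\end{lemma}
\begin{proof}
By the cofibration $Y^+\longrightarrow X^+\longrightarrow\Th(L^m)$, it is enough to show that the zero section induces the zero map on $[\Th(L^m),\Top/\Or]$. Let $d=\dim X+2$ and let $k$ annihilate $\pi_i(\Top/\Or)$ for all $i\leq d$. The $k$--th power map $\Th(L^l)\longrightarrow\Th(L^{kl})$ commutes with the zero sections. Under the Thom isomorphisms it is multiplication by $k$ in cohomology, so it is zero on $H^i(-;\pi_i(\Top/\Or))$ for all $i$. It therefore strictly raises the Atiyah--Hirzebruch filtration, and a composite of $d+1$ such maps induces zero. Take $m_0=k^{d+1}$.
\end{proof}

Choose $m$ so that the lemma applies both to $M\times\S^1$, with the line bundle pulled back from a prequantization of $\omega$, and to $N$, with its tensor product with the line bundle of $ds\wedge d\theta$. Let $(Y_M,\alpha)$ be the corresponding prequantization space with $d\alpha=m\pi^*\omega$. The prequantization space $Y_N$ of $N$ is the quotient of
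$$(Y_M\times\R\times\S^1,\ \alpha+ms\,d\theta)$$
by the strict contactomorphism $(y,s,\theta)\longmapsto(R_{-m\theta}(y),s+1,\theta)$. Both $Y_M$ and $Y_N$ are nilmanifolds.

\begin{lemma}\label{lem:lift}
The path $(\Phi^t)$ lifts to a path $(\widetilde\Phi^t)_{t\in[0,t_0]}$ in $\SCont(Y_M,\alpha)$ which is continuous for the $C^0$--topology, starts at the identity, and for $t>0$ is smooth and generated by the lift $\widetilde X_t$ with $\alpha(\widetilde X_t)=-mH_t$.
\end{lemma}
\begin{proof}
Since $H^2_c(B\times\R^{24};\Z)=0$, the map $\Phi$ has an equivariant lift which is the identity outside the preimage of $B\times D_{t_0}$. This lift changes $\alpha$ by the pullback of a closed $1$--form with compact support in $B\times\R^{24}$. That form has a compactly supported primitive, and rotating the fibres by it gives a strict lift $\widetilde\Phi^{t_0}$. Define $\widetilde\Phi^t$ for $t>0$ by integrating $\widetilde X_t$ backwards from $t_0$.\\

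Over the connected complement of $B\times D_t$ the map $\widetilde\Phi^t$ is a strict lift of the identity, hence a constant rotation. The constant is zero, because it is zero outside $B\times D_{t_0}$. The fields $\widetilde X_t$ are uniformly bounded by Proposition \ref{prop:path}, so $\widetilde\Phi^t$ converges uniformly as $t\to0$. The limit is the identity outside the preimage of $B\times\{0\}$, and therefore everywhere.
\end{proof}

{\bf Proof of Theorem \ref{thm:contact}:} 1. Put $\widetilde\Phi=\widetilde\Phi^{t_0}$. For $t>0$ the maps $\widetilde\Phi\circ(\widetilde\Phi^t)^{-1}$ lie in $\SCont_0(Y_M,\alpha)$, and they converge uniformly to $\widetilde\Phi$. By (S2), the mapping torus of $\widetilde\Phi$ is a smooth structure on $Y_M\times\S^1$ whose class is the pullback of the class in Proposition \ref{prop:path}. This pullback is non-zero by the choice of $m$. Lemma \ref{lem:nil} shows that $\widetilde\Phi$ is not smoothly isotopic to the identity.\\

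2. Over $N_0$ the space $Y_N$ is $Y_M\times I\times\S^1$. With $t$ and $a$ as in \eqref{eq:h}, we lift $h$ to the equivariant homeomorphism
$$\widetilde h(y,s,\theta)=\bigl(R_{msa}(\widetilde\Phi^{t(s)}(y)),\,s,\,\theta-a\bigr),\qquad a=a(\pi(y),s).$$
Where $t(s)>0$ it is smooth, and
$$\widetilde h^*(\alpha+ms\,d\theta)=\bigl(\alpha-ma\,ds+d(msa)\bigr)+ms\,(d\theta-da)=\alpha+ms\,d\theta.$$
For the function $t$ chosen in the proof of Theorem \ref{thm:haupt}, the map $\widetilde h$ is the identity for $s\leq\frac13$ and equals $\widetilde\Phi\times\id$ for $s\geq\frac23$. Using it as a chart, as before, we obtain a second smooth structure with a contact form on the topological space $Y_N$. Call it $Y_N'$.\\

The approximations of $t$ by positive functions give strict contactomorphisms which converge uniformly to $\widetilde h$, together with their inverses. So the identity map $Y_N\longrightarrow Y_N'$ is a strict contact homeomorphism. It conjugates the Reeb flows because $\widetilde h$ is equivariant. By (S2) the class of $Y_N'$ is the pullback of the class of $N'$, which is non-zero by the choice of $m$. Lemma \ref{lem:nil} shows that $Y_N$ and $Y_N'$ are not diffeomorphic.\qed\\

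{\bf Proof of Corollary \ref{cor:groups}:} The map $\Phi$ is a symplectomorphism in the $C^0$--closure of $\Ham(M,\omega)$, and $\widetilde\Phi$ is a strict contactomorphism in the $C^0$--closure of $\SCont_0(Y_M,\alpha)$. Neither lies in the identity component of the diffeomorphism group.\qed

\end{document}
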